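\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\newcommand{\g}{\mathfrak g}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\V}{\mathcal V}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathsf U}
\newcommand{\ee}{\mathbf e}
\newcommand{\ot}{\otimes}

\begin{document}

\title[Uniqueness of the WRT modular functor]{Uniqueness of the Witten--Reshetikhin--Turaev modular functor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Andersen and Ueno identified the vacua modular functor of $\mathfrak{sl}(N)$ with the Witten--Reshetikhin--Turaev modular functor. We show, for every simple Lie algebra and every level, that any modular functor with the same Verlinde numbers, Dehn twist eigenvalues and central charge is isomorphic to the Witten--Reshetikhin--Turaev one, up to an explicit sign twist. In particular the corresponding modular categories are determined by their modular data.
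\end{abstract}

\maketitle

\section{Introduction}

In \cite{AU} Andersen and Ueno constructed an isomorphism between two modular functors attached to $\mathfrak{sl}(N)$ at level $K$. One comes from skein theory and the other from the conformal field theory of \cite{TUY}. The same comparison for other Lie algebras rests on the Kazhdan--Lusztig--Finkelberg equivalence \cite{F}, and its passage to higher genus is treated in \cite{BK,DW}. Direct constructions of that equivalence, and an extension to admissible levels, are given in \cite{CGP,Dir,Adm}. All these results compare two particular theories. In this paper we remove the assumption that the second theory comes from conformal field theory, or from any other particular construction.

Let $\g$ be a simple complex Lie algebra and $K$ a positive integer. Let $P_K$ be the set of dominant weights of level at most $K$, and put
\[
\ell=K+h^\vee,\qquad q=e^{\pi i/\ell},\qquad C(\lambda)=(\lambda,\lambda+2\rho),\qquad \theta_\lambda=q^{C(\lambda)},
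\]
where long roots have square length $2$. We write $\D$ for the modular category of the quantum group at this level and $\V_{\g,K}$ for its modular functor. A \emph{sign character} is a function $\varepsilon:P_K\to\{\pm1\}$ which is multiplicative under fusion. It defines a twist $\V^\varepsilon_{\g,K}$ with the same dimensions and Dehn twist eigenvalues (see section \ref{MF}).

\begin{theorem}\label{Main}
Let $\g$ and $K$ be arbitrary. Let $\V$ be a modular functor with label set $P_K$ and the central charge of $\V_{\g,K}$. Suppose that the dimensions of its spaces for three-pointed spheres are the level $K$ fusion coefficients, and that the Dehn twist around a point labelled $\lambda$ acts by $\theta_\lambda$. Then there is an isomorphism of modular functors
\[
\V^\varepsilon_{\g,K}\longrightarrow \V
\]
for a unique sign character $\varepsilon$. The value $\varepsilon(\lambda)$ is the sign of $S_{0\lambda}/S_{00}$, where $S$ is the $S$-matrix of $\V$.
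\end{theorem}

The vacua modular functor satisfies these hypotheses, with the Kac--Peterson $S$-matrix. So Theorem \ref{Main} contains the isomorphism of \cite{AU} and its analogue for every $\g$. The proof uses neither of them. It is deduced from the following genus zero statement.

\begin{theorem}\label{Cat}
For every $\g$ and $K$, a modular category with the modular data of $\D$ is ribbon equivalent to $\D$, by an equivalence which fixes every label.
\end{theorem}

Modular data do not determine a modular category in general \cite{MS}. The closest earlier results are the reconstruction theorems for $\mathfrak{sl}(N)$ \cite{KW,CGY}, for the orthogonal and symplectic groups \cite{TW}, and for $G_2$ \cite{MW}. A uniqueness theorem of a different kind for the classical types and $G_2$ is in \cite{P}. In types $A$, $C$ and $G_2$ these give essentially Theorem \ref{Cat}. We know of no published uniqueness theorem for $E_6$, $E_7$, $E_8$ or $F_4$ beyond the lowest levels. The reconstruction theorems just quoted assume only the fusion rules. We need the twists as well, and we do not settle the classification from fusion rules alone.

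The idea of the proof is to let a small object $V$ act on the whole category, and to determine the resulting matrices one pair of labels at a time. Path models and Jucys--Murphy elements are used in this way in \cite{LR,MW}, and the matrices are cells in the sense of Ocneanu. When $\g$ has a minuscule weight, we need only matrices which are rigid in the manner of hypergeometric local systems. For $E_8$, $F_4$ and $G_2$ this fails. There we show that each matrix is generated by its rows of smaller norm, and we use induction on the norm. In all cases the matrices are first found up to rescaling. The rescalings can be made consistent because a certain cell complex in the alcove is acyclic. No step requires the level to be large.

Since $\D$ is unitary, we get the following application.

\begin{corollary}
Let $\V$ be as in Theorem \ref{Main}, with $S_{0\lambda}/S_{00}>0$ for all $\lambda$. Then $\V$ has a unitary structure, and it extends to the Witten--Reshetikhin--Turaev TQFT.
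\end{corollary}

Section \ref{MF} recalls modular functors. Section \ref{Paths} sets up the path model, and section \ref{QG} proves the facts we need about the quantum group. Theorem \ref{Cat} is proved in sections \ref{Min} and \ref{Quasi}. In section \ref{Higher} we recover the $S$-matrix from the twists and deduce Theorem \ref{Main}.

\section{Modular functors}\label{MF}

We use the axioms of \cite[Chapter 5]{BK} for a modular functor with central charge; \cite{AU} uses Walker's variant. The following is proved in \cite[\S\S5.4--5.7]{BK} and \cite{EP}. See also \cite[\S2]{G}.

\begin{theorem}\label{BKEP}
A modular functor determines a modular category whose simple objects are indexed by the labels. Its fusion coefficients, twists and $S$-matrix are those of the modular functor. Two modular functors with the same labels and central charge are isomorphic if and only if their categories are ribbon equivalent by an equivalence fixing every label.
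\end{theorem}

The category $\D$ is the quotient of the category of tilting modules for Lusztig's quantum group by the negligible morphisms. Its simple objects are the Weyl modules $V_a$, $a\in P_K$, with twists $\theta_a$ and positive dimensions $d_a$. It is unitary \cite{W,X}. If two labels differ by a positive root $\alpha=b-b'$, then $C(b)-C(b')=(b+\rho,\alpha)+(b'+\rho,\alpha)$. Hence
\begin{equation}\label{gap}
0<C(b)-C(b')<2\ell,\qquad\text{and so }\theta_b\ne\theta_{b'}.
\end{equation}

Let $\varepsilon$ be a sign character, and call $a$ odd if $\varepsilon(a)=-1$. For a modular category $\C$ with these fusion rules, define $\C^\varepsilon$ by changing the sign of the braiding between odd objects and multiplying the pivotal structure by $\varepsilon$. This preserves twists, double braidings and Gauss sums, and multiplies dimensions by $\varepsilon$. We let $\V^\varepsilon_{\g,K}$ be the modular functor of $\D^\varepsilon$.

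\section{The path model}\label{Paths}

Until section \ref{Higher}, $\C$ is a modular category with the modular data of $\D$. Every construction is made in both categories, and we say that its result \emph{agrees} if it is the same in both. The sign $\doteq$ means equality up to a non-zero factor formed from dimensions. We number nodes as in Bourbaki.

\subsection{Blocks and gauges}

Let $V$ be the vector representation in the classical types, and the representation of dimension $27$ or $56$ for $E_6$ or $E_7$. For $E_8$, $F_4$ and $G_2$, let $V=V_\vartheta$, where $\vartheta$ is the highest short root. For $E_8$ at level $1$ there is only one label, and nothing to prove. The object $V\ot V$ is multiplicity free. We call its summands \emph{channels}, with projections $\Pi_\mu$, and we use these to identify $\End(V\ot V)$ in $\C$ and $\D$.

Put $M_{ab}=\Hom(V_b,V_a\ot V)$. For $a\ne b$ this is a line if $b-a$ is a weight of $V$, and zero otherwise. The \emph{block} of a pair of labels is
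\[
B(a,c)=\Hom(V_c,V_a\ot V\ot V)=\bigoplus_b M_{ab}\ot M_{bc}.
\]
The labels $b$ with non-zero summand are its \emph{indices}, and $p_b$ is the projection onto that summand. The algebra $\End(V\ot V)$ acts on the block. Let $\sigma$ be the braiding and put $T=\sum\theta_bp_b$. The balancing axiom gives
\begin{equation}\label{JM}
T\sigma T=\theta_a\theta_c\,\sigma^{-1}.
\end{equation}
Up to twists, $T\sigma$ is a generalized rotation operator on $\Hom(V_a^*\ot V_c,V\ot V)$. Its trace is a generalized Frobenius--Schur indicator, and so is a function of the modular data \cite{NS,BJT}. Thus $\tr(T\sigma)$ agrees. Taking $a=0$ shows that the eigenvalue of $\sigma$ on each channel agrees.

A block is \emph{matched} if there is an isomorphism between its two versions which commutes with $\End(V\ot V)$ and all $p_b$. The traces of all words in these operators then agree. One-dimensional blocks are matched, since the fusion rules tell us which channel occurs.

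Up to dimensions, the entry $p_dxp_b$ of $x\in\End(V\ot V)$ is the value of a planar wheel. Its rim is coloured $a,b,c,d$, its four spokes are coloured $V$ or $V^*$, and its hub is $x$. Turning the wheel by one step shows that it is also an entry, between the indices $a$ and $c$, of a block from $b$ to $d$. We refer to this as \emph{rotation}. It turns a crossing into the opposite crossing.

A \emph{gauge} is a family of isomorphisms between the two versions of the spaces $M_{ab}$. If $V$ is self-dual, then $M_{ba}=M_{ab}^*$, and we require gauges to respect this, except in type $A$. This is possible because the Frobenius--Schur indicator of $V$ agrees.

\begin{lemma}\label{crit}
Suppose a gauge intertwines $\sigma$ on all blocks between labels occurring in powers of $V$. Then the subcategories of $\C$ and $\D$ generated by $V$ are ribbon equivalent, by an equivalence fixing all labels.
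\end{lemma}

\begin{proof}
The space $\mathcal P_n(c)=\Hom(V_c,V^{\ot n})$ is a sum, over paths from $0$ to $c$, of tensor products of spaces $M_{ab}$. The gauge therefore identifies the two versions of
\[
\Hom(V^{\ot m},V^{\ot n})=\bigoplus_c\Hom(\mathcal P_m(c),\mathcal P_n(c)).
\]
This respects composition, the maps $x\mapsto x\ot1$, and the braid generators. Since $1\ot x$ is obtained from $x\ot1$ by composing with braids, it respects tensor products. Now pass to direct sums and summands. Labels are preserved, and hence so are twists.
\end{proof}

\begin{lemma}\label{diag}
Suppose $V$ is self-dual and $\dim M_{ab}\le1$ for all $a,b$. A gauge which intertwines $\sigma$ on all $B(a,c)$ with $a\neq c$ does so on all blocks.
\end{lemma}

\begin{proof}
By rotation, an off-diagonal entry of $B(a,a)$ is an entry of some $B(b,b')$ with $b\ne b'$. The diagonal entries follow from the partial trace identity $\sum_cd_c\,\sigma_{bb}|_{B(a,c)}=\theta_Vd_b$.
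\end{proof}

\subsection{Rigid blocks}

The next lemma is a version of the residue computations for BMW algebras in \cite{BB} and for hypergeometric groups in \cite{BH}.

\begin{lemma}\label{rigid}
Suppose the summands of $B(a,c)$ are lines, and at most three channels occur, with distinct eigenvalues $\lambda_1,\lambda_2,\lambda_3$ of $\sigma$. Suppose the third has multiplicity one. Let $\Pi$ be its projection and put $y_b=\tr(p_b\Pi)$.
\begin{enumerate}
\item The sum of the $y_b$ over the indices with a given twist agrees.
\item For $b\ne b'$ we have
\[
\Big(1+\lambda_1\lambda_2\frac{\theta_b\theta_{b'}}{\theta_a\theta_c}\Big)\sigma_{bb'}=\frac{(\lambda_3-\lambda_1)(\lambda_3-\lambda_2)}{\lambda_3}\,\Pi_{bb'}.
\]
So if $y_by_{b'}\ne0$ in $\D$, then for every $x\in\End(V\ot V)$ the entry $x_{bb'}$ is the same multiple of $\Pi_{bb'}$ in both categories.
\item If all $y_b$ agree and are non-zero, then the block is matched and all off-diagonal entries of $\sigma$ are non-zero.
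\end{enumerate}
\end{lemma}

If only two channels occur, $\lambda_2$ may be chosen arbitrarily.

\begin{proof}
Rescale $T$ so that $Z=T\sigma$ is an involution, and call its eigenvalues $\tau_b$. Let $n=\dim B(a,c)$ and
\[
\sigma^{(i)}=\sigma+(\lambda_i-\lambda_3)\Pi,\qquad \chi_i(z)=\det\big(z-Z(\sigma^{(i)})^{-1}\big).
\]
Then $\chi_3$ is the characteristic polynomial of $T$. As $\Pi$ has rank one, $\chi_i$ is affine in $\lambda_i^{-1}$. Hence $\chi_3=u\chi_1+(1-u)\chi_2$, with $u\ne0,1$ depending only on the $\lambda_i$.

Put $\kappa=-1/\lambda_1\lambda_2$ and $\chi^*(z)=z^n\chi(\kappa/z)$. For $i=1,2$ both $Z$ and $\sigma^{(i)}$ satisfy quadratic equations, so their joint composition factors have dimension at most two. A two-dimensional factor contributes a polynomial $z^2+pz+\kappa$ to $\chi_i$, and so the constant $\kappa$ to $\Psi_i=\chi_i^*/\chi_i$. The same holds for a pair of one-dimensional factors $(\pm1,\lambda_1)$, $(\mp1,\lambda_2)$. The factors left unpaired are determined by $\tr Z$ and the multiplicities of $\lambda_1,\lambda_2$. Thus $\Psi_1$ and $\Psi_2$ agree. They are distinct, since $\Psi_1(\infty)/\Psi_2(\infty)=\lambda_2/\lambda_1$. The second equation $\chi_3^*=u\Psi_1\chi_1+(1-u)\Psi_2\chi_2$ now determines $\chi_1$. Part (1) follows from
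\[
\frac{\chi_1}{\chi_3}=1-\Big(\frac{\lambda_3}{\lambda_1}-1\Big)\sum_b\frac{y_b\tau_b}{z-\tau_b}.
\]

For (2), take entries of $\sigma+\lambda_1\lambda_2\sigma^{-1}$ and use \eqref{JM}. For (3), rescale the basis so that $\Pi_{bb'}=y_{b'}$. Part (2) gives the off-diagonal entries of $\sigma$, and $\sigma\Pi=\lambda_3\Pi$ gives the diagonal ones.
\end{proof}

\subsection{The alcove complex}

Let $\widehat W$ be the affine Weyl group at level $K$, acting without $\rho$-shift. The labels are the weights in its closed fundamental alcove. \emph{Folding} a point into this alcove does not increase its distance from any point of the alcove. In particular it does not increase its norm.

\begin{lemma}\label{acyc}
Let $\Lambda$ be a translate of a lattice which is preserved by $\widehat W$. The complex of Delaunay faces of $\Lambda$ contained in the alcove is acyclic. So is its subcomplex of faces of a given Delaunay cell whose centre lies in the alcove.
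\end{lemma}

\begin{proof}
The vertices of a face are the points of $\Lambda$ nearest to some point $p$. If there are vertices strictly on both sides of a mirror, then $p$ lies on the mirror. The reflection then preserves the face and reverses its orientation. Send such faces to $0$, and fold all other faces into the alcove. This map $r$ on cellular chains is $\widehat W$-invariant. For a face $Q$ of the first kind we get $r(\partial Q)=-r(\partial Q)$, so $r(\partial Q)=0$. Hence $r$ is a chain retraction of the contractible Delaunay complex onto our subcomplex. It preserves the faces of a cell centred in the alcove, because folding does not increase the distance to the centre.
\end{proof}

For the root lattices $A_2$, $D_4$, $E_6$, $E_7$, $E_8$, the Delaunay faces of dimension at most three are simplices whose edges are roots. Every such edge and triangle is a face. For $E_6$ and $E_7$, the points differing from a given weight of another coset by a minuscule weight are the vertices of a Delaunay cell. See \cite{CS}.

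\section{The representation theory of the quantum group}\label{QG}

In this section we work in $\D$ and $\g$ is exceptional. We assume $K\ge2$, and $K\ge3$ for $E_8$. Let $X,Y\in\{V,V^*\}$. Then $X\ot Y$ is a multiplicity free semisimple module. We write $v_\gamma$ for a vector of non-zero weight $\gamma$. The Weyl group is transitive on pairs of such weights with a given inner product.

\subsection{Expectation values}

The \emph{expectation value} of a module map $V_c\to V_a\ot X\ot Y$ is the coefficient of the highest weight vector of $V_a$ in the image of that of $V_c$. The presentation of Weyl modules \cite[1.20]{APW} shows that this identifies such maps with
\[
\widetilde B=\{v\in(X\ot Y)[c-a]:\ E_i^{(n)}v=0\text{ for all }n>a_i\},
\]
where the $a_i$ are the Dynkin labels of $a$. The block is a quotient of $\widetilde B$.

Drinfeld's central elements, acting on $V_a\ot X$, act on expectation values by operators on $(X\ot Y)[c-a]$. Their entries are Laurent polynomials in $q$ and $q^a$, so we may deform $a$ to a generic weight $\lambda$ and $q$ to a generic value. These operators are triangular: they do not raise the weight $\gamma$ of the first factor, and their diagonal entries are the central characters of the weights $a+\gamma$.

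The point $a+\gamma+\rho$ lies in the closed alcove of level $\ell$, unless it is a reflection of $a+\rho$ in a wall, in which case $(a,\gamma)\geq0$. So the character of a label $b\ne a$ occurs only at $\gamma=b-a$, and that of $a$ only where $(a,\gamma)\ge0$. This has two consequences.
\begin{itemize}
\item[(E1)] For $b\ne a,c$, the projection $p_b$ and its image deform to rational functions of $q$ and $q^\lambda$ which are regular at our point.
\item[(E2)] If all first weights $\gamma$ of $v\in\widetilde B$ satisfy $(a,\gamma)\le j$, then the image of $v$ in the block involves only indices with $(a,b-a)\le j$.
\end{itemize}

\begin{lemma}\label{nonzero}
Let $a,b,c$ be distinct labels such that $\gamma=b-a$ and $\gamma'=c-b$ are weights of $X$ and $Y$. Suppose the dominant conjugate $\mu$ of $c-a$ is a label. Then the channel $\mu$ has multiplicity one in the block, and $\tr(p_b\Pi_\mu)\ne0$.
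\end{lemma}

\begin{proof}
The multiplicity is one by the Kac--Walton formula, and it is also one before passing to $\D$. Let $m:X\ot Y\to V_\mu$ be the projection. By unitarity it suffices to show that $m$ does not kill the expectation value of the path $(a,b,c)$. By (E1) this is the specialization of $j_{\gamma\gamma'}(\lambda)=J(\lambda)(v_\gamma\ot v_{\gamma'})$, where $J$ is the fusion operator.

The dynamical Weyl group intertwines $J(\lambda)$ with $J(w\cdot\lambda)$ and commutes with $m$. A simple reflection acts on an extremal vector by a monomial, times possibly the quotient of the quantum integers at its two ends \cite[Lemma 4, Corollary 8, Proposition 12, \S4.1]{EV}. Hence the coefficients of $m(j_{\gamma\gamma'}(\lambda))$ and $m(j_{w\gamma,w\gamma'}(w\cdot\lambda))$ differ by monomials and by powers of quantum integers $[\langle\nu+\rho,\alpha^\vee\rangle]$, with $\nu\in\{\lambda,\lambda+\gamma,\lambda+\gamma+\gamma'\}$. These are non-zero at $\lambda=a$, because $a,b,c$ are labels. If $w\gamma$ is the lowest weight of $X$, then $j_{w\gamma,w\gamma'}=v_{w\gamma}\ot v_{w\gamma'}$.

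It remains to find one pair with $\gamma$ lowest, $\gamma+\gamma'$ conjugate to $\mu$, and $m(v_\gamma\ot v_{\gamma'})\ne0$. The map $m(v_\gamma\ot\cdot)$ is non-zero and commutes with the $F_i$ up to scalars. Its image therefore contains the lowest weight vector of $V_\mu$. This gives the pair unless $X=V_\mu=V_\vartheta$. In that case $z_0=m(v_{-\vartheta}\ot v_\vartheta)\ne0$. There is a unique node $i_0$ with $F_{i_0}v_\vartheta\ne0$, and all other $F_i$ kill $z_0$. Hence
\begin{equation}\label{base}
m(v_{-\vartheta}\ot v_{\vartheta-\alpha_{i_0}})\ \text{ is a non-zero multiple of }\ F_{i_0}z_0\ne0.\qedhere
\end{equation}
\end{proof}

For $E_6$, $E_7$ and $E_8$ there are blocks as in Lemma \ref{rigid} with three channels and $c-a$ conjugate to the third. Their indices lie among the points $\frac12(a+c)\pm\ee_i$, where the $\ee_i$ are $5$, $6$ or $7$ orthonormal vectors and $\pm\ee_i\pm\ee_j$ are roots. We call these \emph{orthoplex blocks}. By \eqref{gap}, only antipodal indices can have the same twist.

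\begin{lemma}\label{equal}
If antipodal indices $b,\bar b$ of an orthoplex block have the same twist, then $y_b=y_{\bar b}$ in $\D$.
\end{lemma}

\begin{proof}
Deform as above. On $(V\ot V)[c-a]$ the eigenvalues of $T$ are, up to a common factor, $q^{\pm2x_j}$ with $x_j=(\lambda+\rho+\frac12(c-a),\ee_j)$. For generic parameters, the proof of Lemma \ref{rigid} expresses $y_b$ through $q$, its own eigenvalue, and the set of all eigenvalues. So $y_{\bar b}$ is obtained from $y_b$ by inverting $q^{2x_i}$, where $\ee_i$ is the axis of $b$. Our point is fixed by this substitution, and both functions are regular there by (E1).
\end{proof}

\subsection{Two spanning lemmas}\label{span}

Now let $\g$ be $E_8$, $F_4$ or $G_2$. The weight lattice is generated by the short roots, and is of type $E_8$, $D_4$ or $A_2$. Rescale the inner product to $\langle\,,\rangle$ so that short roots have $|\gamma|^2=2$. We write $a\sim b$, and call $a,b$ \emph{neighbours}, if $b-a$ is a short root. Neighbours of equal norm are conjugate under $W$. So neighbouring labels have different norms, and the larger exceeds the smaller by a positive root.

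The map $z\mapsto(E_iz)$, with $i$ running over the short nodes, is a bijection from $V[0]$ to $\bigoplus V[\alpha_i]$. It is injective because $V$ is simple, and the dimensions are equal.

\begin{lemma}\label{two}
Let $a\sim c$ and $|a|<|c|$. Call an index $b$ of $B(a,c)$ \emph{low} if $|b|<|c|$, or if $b=c$ and $|c|^2=|a|^2+2$. Let $L$ be the sum of the low summands. Then $B(a,c)=L+\sigma^{\pm1}L$ for a suitable sign.
\end{lemma}

\begin{proof}
Put $\deg\gamma=\langle a,\gamma\rangle$, $\beta=c-a$ and $k=\deg\beta\ge0$. Write $v\in\widetilde B$ as $\sum v_j$ according to the degree of the first factor. The conditions with $a_i=0$ hold for each $v_j$ separately.

If $a_i\ge1$ and $n>a_i$, comparing lengths shows that $\beta+n\alpha_i$ is a weight of $V\ot V$ only if $\alpha_i$ is short, $a_i=1$, $n=2$ and $\langle\beta,\alpha_i\rangle=-1$. That weight space is spanned by $v_{\alpha_i}\ot v_{\beta+\alpha_i}$ and its flip. So there are two further equations for each such $i$. The first involves the terms of $v$ with first weights $-\alpha_i$ and $0$, of degrees $-1$ and $0$. The second involves first weights $\beta$ and $\beta+\alpha_i$, of degrees $k$ and $k+1$.

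If $k\ge1$, put $v'=\sum_{j\le0}v_j$. If $k=0$, put $v'=\sum_{j<0}v_j+z\ot v_\beta$, where $z\in V[0]$ is chosen so that the first equations hold and $E_iz=0$ whenever $a_i=0$. In both cases $v'\in\widetilde B$. The first degrees of $v'$ and the second degrees of $v-v'$ are at most $\max(k-1,0)$. By (E2), vectors with such first degrees map into $L$. By triangularity of the $R$-matrix, one of $\sigma^{\pm1}$ turns the bound on second degrees into the same bound on first degrees.
\end{proof}

The coefficients $m_i$ of $\vartheta^\vee$ in the simple coroots are all at least $2$. For $c\ne0$ put $n(c)=\min(3,\langle c,\vartheta\rangle)$. Then $n(c)=3$, except that $n(c)=2$ for $c=\vartheta$, and for $c=\omega_1$ in types $E_8$ and $F_4$.

\begin{lemma}\label{cyc}
The channel $V$ of $B(c,c)$, which is a copy of $M_{cc}$, is spanned by the projections of the summands with index $e$ satisfying $|e|^2\le|c|^2-2n(c)+2$.
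\end{lemma}

\begin{proof}
Put $n=n(c)$, grade $V$ by $\deg\gamma=\langle c,\gamma\rangle$, and let $m:V\ot V\to V$ be the projection. Consider the Levi subalgebra of the nodes with $c_j=0$. Over it, $V$ is a sum of simple modules of non-zero quantum dimension. Every Levi invariant $y$ of weight $0$ in $V_{\le-n}\ot V_{\ge n}$ lies in $\widetilde B$, since the remaining conditions involve only first degrees $0,\pm1$. By (E2) it involves only the stated indices. So it suffices to show that the vectors $m(y)$ span the Levi invariants in $V[0]$.

Let $z\neq0$ be such an invariant, orthogonal to all $m(y)$. Since the quantum dimensions are non-zero, $m(V_{\ge n}\ot z)=0$. Applying the $E_i$ gives $m(V_{\ge n}\ot U^+z)=0$.

Suppose $E_iz\ne0$, so that $c_i\ge1$. Let $\delta$ be the sum of the simple roots on the path from $i$ to $i_0$. Then $v_\delta\in U^+z$. The weights with $\langle\gamma,\vartheta\rangle=1$ span a minuscule module for the stabilizer of $\vartheta$. On it $m$ gives an invariant pairing with values in $V[\vartheta]$, which is non-zero by \eqref{base} and cyclic symmetry. Hence $m(v_{\vartheta-\delta}\ot v_\delta)\ne0$, and so $\deg(\vartheta-\delta)<n$.

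If also $E_{i'}z\ne0$ with $i'\ne i$, we may assume that $i'$ is not on the path from $i$. Then $\deg(\vartheta-\delta)\ge(m_i-1)+m_{i'}\ge3$, which is impossible. So $E_iz\ne0$ for exactly one $i$. The pairing of $z$ with $z_0$ is therefore a non-zero multiple of the $(i,i_0)$ entry of the inverse of the quantum Cartan matrix of the short nodes. This entry is positive, because $[2]$ exceeds the spectral radius of that diagram. But $\deg\vartheta\ge n$ gives $m(v_\vartheta\ot z)=0$, so the pairing vanishes. This is a contradiction.
\end{proof}

\section{The genus zero isomorphism in the presence of a minuscule weight}\label{Min}

Given a gauge, we write $r$ for the ratio of a non-zero wheel value in $\C$ to the corresponding value in $\D$.

\subsection{The classical types}

In types $B$ and $D$ we first consider only integral weights. The blocks with $a\ne c$ have dimension at most two, and in type $A$ so do all blocks. On a two-dimensional block, with indices $b,b'$, a multiple $g$ of $\sigma$ has eigenvalues $\xi,-\xi^{-1}$. Here $\xi=q^{1/2}$ in type $C$ and $\xi=q$ otherwise. Equation \eqref{JM} gives
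\[
g_{bb}=\frac{\xi-\xi^{-1}}{1-\tau},\qquad\tau=\theta_b/\theta_{b'}.
\]
This is an eigenvalue only if $\tau=\xi^{\pm2}$. If $b-b'=\alpha$ is of the form $\pm\ee_i\pm\ee_j$, then the numbers $\tau\xi^{\pm2}$ are $q^{2(b+\rho,\alpha)}$ and $q^{2(b'+\rho,\alpha)}$, which are not $1$. The only other case is $\{b,b'\}=\{a,a+\ee_i\}$ in type $B_n$, with $M_{aa}\ne0$. Then $\tau^{\pm1}=q^{2x+1}$ with $\frac32\le x\le\ell-\frac72$. So these blocks are matched and have non-zero off-diagonal entries.

Thus $r$ is a $2$-cochain on the squares of the cubical complex of $\Z^n$ in the alcove. In type $A$ we use weights of $\mathfrak{gl}(N)$ and divide by translation by $(1,\dots,1)$. In the braid relation, the coefficient which reverses three steps along different axes has one term on each side. Hence $r$ is a cocycle. By Lemma \ref{acyc} it is a coboundary; in type $A$ we also use $H^2(\Z,\mathbb C^*)=0$. So we may choose the gauge with $r=1$.

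In type $B$ we still have the lines $M_{aa}$, present when the last coordinate of $a$ is positive. The two off-diagonal entries of $B(a,a+\ee_i)$ are rotations of each other, and their product agrees. So their ratio $r$ is a sign. The braid relation for the steps $0,\pm\ee_i,\pm\ee_j$ shows that these signs form a $1$-cocycle on the subcomplex of such $a$. That subcomplex is empty, a point, or a translate of the complex at level $K-2$. We may therefore remove the signs by changing the gauge on the $M_{aa}$.

Lemmas \ref{crit} and \ref{diag} now prove Theorem \ref{Cat} in types $A$ and $C$. In types $B$ and $D$ they give an equivalence $\C_0\simeq\D_0$ of the integral parts.

\subsection{The spin weights}

The following argument is modelled on the theory of minimal modular extensions \cite{LKW}. The centralizer of $\C_0$ consists of $0$ and the invertible label $\zeta=K\omega_1$. We have $\theta_\zeta=(-1)^K$, and $\theta_{\zeta a}=-\theta_\zeta\theta_a$ for spin weights $a$. The equivalence defines an \'etale algebra
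\[
A=\bigoplus_{a\text{ integral}}V_a\boxtimes V_a^*\quad\text{in }\C\boxtimes\D^{\rm rev}.
\]
By \cite{KO}, its local modules form a modular category $\mathcal B$ of dimension $4$ with Gauss sum $2$, and the span of their classes is invariant under the $S$-matrix.

The class of an $A$-module is a matrix, indexed by pairs of labels, which commutes with fusion by $\C_0$. Its $S$-transform is therefore supported on pairs with the same character on $\C_0$. These are the pairs $(a,a)$ and $(a,\zeta a)$. By $S$-invariance, the classes of local modules have this support themselves. So all twists of $\mathcal B$ are $\pm1$.

Now $\mathcal B$ contains the invertible object $j=A\ot(V_\zeta\boxtimes1)\ne A$. Its twists exclude the Ising categories, so it is pointed, with group $\Z_2^2$. The Gauss sum shows that it has a simple object $M\ne A,j$ of twist $1$. Then $A\oplus M$ is a Lagrangian algebra which meets both factors trivially. By \cite[Theorem 3.6]{DNO} it is the graph of a braided equivalence $\C\simeq\D$, which preserves twists since all dimensions are positive. This equivalence fixes the integral labels, and sends a spin label $a$ to $a$ or $\zeta a$.

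If $K$ is even, the twists force it to fix every label. If $K$ is odd, then $j\ot M$ also has twist $1$, so we can arrange that $\omega_n$ is fixed. In type $D$ so is $\omega_{n-1}$, since it occurs in $V\ot V_{\omega_n}$ and $\zeta\omega_{n-1}$ does not. The fundamental weights generate the fusion ring, so again every label is fixed.

\subsection{The types $E_6$ and $E_7$}

For $K=1$ all blocks are at most one-dimensional, so let $K\ge2$. The eigenvalues of $\sigma$ on the non-trivial channels are
\[
q^{4/3},\ -q^{-2/3},\ q^{-26/3}\quad(E_6),\qquad q^{3/2},\ -q^{-1/2},\ q^{-21/2}\quad(E_7).
\]
They are distinct. A block with $a\ne c$ is an orthoplex block or has dimension at most two. The latter are matched by Lemmas \ref{rigid} and \ref{nonzero}.

In an orthoplex block, let $b,\bar b$ have the same twist. Then $y_b+y_{\bar b}$ agrees. By rotation, $\sigma_{b\bar b}\sigma^{-1}_{\bar bb}$ is computed in a block from $b$ to $\bar b$. This is a matched two-dimensional block for $E_7$, and a line for $E_6$. Hence $y_by_{\bar b}$ agrees. Since $y_b=y_{\bar b}$ in $\D$ by Lemma \ref{equal}, both agree. So all blocks with $a\ne c$ are matched, and their off-diagonal entries are non-zero.

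Folding gives two existence statements. First, two antipodal indices of an orthoplex block always differ by roots from some third index: fold a point on another axis. Second, a Delaunay face of dimension at most three in the alcove has, in each other coset of the root lattice, a label adjacent to all its vertices. Here adjacent means differing by a minuscule weight. Indeed, such a weight exists because $V$ contains both four-dimensional representations of a subsystem $A_3$, and we fold it.

\begin{lemma}\label{nerve}
Consider the bipartite graph of adjacent labels in two cosets. Let $r$ be a $\mathbb C^*$-valued function on its oriented $4$-cycles. Suppose that for every pair $a,c$ in either coset there is a function $r_{ac}$ with $r(a,b,c,d)=r_{ac}(b)/r_{ac}(d)$. Then $r$ is a coboundary.
\end{lemma}

\begin{proof}
Take $r_{ca}=r_{ac}^{-1}$. For a Delaunay triangle $a,c,e$ of the first coset, and $b$ adjacent to all three, consider $r_{ac}(b)r_{ce}(b)r_{ea}(b)$. The hypothesis for pairs in the second coset shows that this is independent of $b$. It is a cocycle, since every tetrahedron has such a $b$. By Lemma \ref{acyc} we may rescale the $r_{ac}$ to make it trivial.

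For fixed $b$, the numbers $r_{ac}(b)$ then form a $1$-cocycle on the faces in the alcove of the cell centred at $b$. By Lemma \ref{acyc} again, $r_{ac}(b)=\phi(a,b)/\phi(c,b)$. Dividing by the coboundary of $\phi$, we get $r(a,b,c,d)=1$ whenever $c-a$ is a root. Otherwise $\g=E_7$, and $a,c$ are antipodal in the orthoplex block $B(b,d)$. A third index $e$ then gives $r_{bd}(a)=r_{bd}(e)=r_{bd}(c)$.
\end{proof}

For $E_7$ the ratios of off-diagonal entries satisfy this hypothesis, since the blocks are matched. Lemmas \ref{diag} and \ref{crit} complete the proof.

For $E_6$ the graph is directed. Let $b,b'$ differ by a root, and consider their blocks for $V\ot V^*$ and $V^*\ot V$. The indices are the common successors $c$ and the common predecessors $a$, respectively. Within each block the indices differ by roots, so the twist operators $T,T'$ have simple spectrum. Let $\varsigma,\varsigma'$ be the crossings between the two blocks, and put $x=\varsigma'\varsigma$. As in \eqref{JM}, we have $\varsigma(Tx)\varsigma^{-1}=\theta_b\theta_{b'}T'^{-1}$.

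The operator $x$ is a scalar plus a non-zero multiple of the rank one projection $\Pi$ onto the adjoint channel. So the characteristic polynomial of $Tx$ determines the numbers $\tr(p_c\Pi)$, which are non-zero by Lemma \ref{nonzero}. Hence $x$ agrees up to diagonal conjugation. The rows of $\varsigma$ are eigenvectors of $Tx$, and so agree up to scaling. It follows that the ratio for an entry of $\varsigma$, which is a rotated entry of $\sigma$, has the form $u(a)w(c)$. The ratios for the off-diagonal entries of $x$ and of $\varsigma\varsigma'$ are quotients of two values of $w$ and of $u$, respectively.

These last entries belong to the $4$-cycles whose edges alternate in direction. The ratio for such a cycle does not depend on which diagonal is used. Indeed, adding one crossing turns four consecutive powers of $\sigma$ into a clasp, the two planar tangles, and the rotated inverse clasp, so the cubic equation for $\sigma$ relates the two clasps.

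We may therefore apply Lemma \ref{nerve} to each of the three pairs of cosets. After this change of gauge, $u$ and $w$ are constant. So the ratio for $\sigma_{bb'}$ in $B(a,c)$ is a function $\eta(b,b')$ of the edge alone. Every Delaunay triangle lies among the indices of a matched block, so $\eta$ is a cocycle. By Lemma \ref{acyc} it is the coboundary of a function $\psi$. Rescaling the gauge on each $M_{ab}$ by $\psi(b)^{\pm1}$ makes it trivial. The entries between antipodal indices then agree as well, by comparison with a third index. Lemma \ref{crit} completes the proof.

\section{The genus zero isomorphism for $E_8$, $F_4$ and $G_2$}\label{Quasi}

For $E_8$ at level $2$, and for $F_4$ and $G_2$ at level $1$, all blocks with $a\ne c$ have dimension at most one, and Lemma \ref{diag} applies. For the other levels we use the notation of section \ref{span}.

\subsection{The endomorphisms of $V\ot V$}

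The eigenvalues of $\sigma$ are as follows. The last channel is absent for $E_8$ at level $3$.
\[
\begin{array}{c|c|c|l}
&1&V&\text{remaining channels}\\\hline
E_8&q^{-60}&-q^{-30}&q^{-12}\ (\omega_1),\quad -1\ (\omega_7),\quad q^2\ (2\vartheta)\\
F_4&q^{-12}&q^{-6}&-q^{-3}\ (\omega_1),\quad -1\ (\omega_3),\quad q\ (2\vartheta)\\
G_2&q^{-4}&-q^{-2}&-1\ (\omega_2),\quad q^{2/3}\ (2\vartheta)
\end{array}
\]
On the remaining channels, each of $\sigma$, $\sigma^2$ and $\sigma-\sigma^{-1}$ takes distinct values. Let $s$ be the eigenvalue on $V$, so that $\theta_Vs^2=1$. Let $\U$ be the cup-cap, $I=\Pi_V$, $R$ the rotation by one step, and $H=R(I)$. The relations below are those of the quantum exceptional series \cite{MST}. We derive them, since we need them at our roots of unity.

\begin{lemma}\label{box}
The operator $R$ agrees, and the following hold.
\begin{enumerate}
\item $I-H=\alpha(1-\U)+\beta(\sigma-\sigma^{-1})$ for constants $\alpha$ and $\beta\ne0$.
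\item Each of $\{1,\U,I,H,\sigma\}$ and $\{1,\U,I,H,H^2\}$ spans $\End(V\ot V)$.
\item $I$ is a linear combination of $1,\U,\sigma,H,H\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The involution $R$ preserves the trace form. It exchanges $1$ with $\U$ and $\sigma$ with $\sigma^{-1}$. These four elements are independent. Their span is non-degenerate, being stable under complex conjugation. If there are five channels, $R$ acts by a sign on the orthogonal line.

View $\End(V\ot V)$ as the invariants in $V^{\ot4}$. Then $R=\theta_V\sigma_2\sigma_1\sigma_2$, where $\sigma_1$ is multiplication by $\sigma$ and $\sigma_2=R\sigma_1R$. With five channels the table gives $\det R=\theta_V^5(\det\sigma_1)^3=1$, so the sign is $+$. Thus $R$ agrees, and its $(-1)$-eigenspace is spanned by $1-\U$ and $\sigma-\sigma^{-1}$. This gives the equation in (1).

Suppose $\beta=0$, and put $D=\dim V$. As $H$ acts by $1$ on the trivial channel, $H=I+(\U-1)/(D-1)$. From $\sigma_2H=sH$ we get that $IH$ and $\sigma H^2$ have the same quantum trace. This reads
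\[
\theta_V+(D-2)\theta_V^{-1}+(D-1)(D-3)s=(D-1)(D-2).
\]
Its imaginary part gives $D=3$ or $D=1-2\operatorname{Re}s$. By Weyl's formula $D$ increases with $K$. It exceeds $3.2$ for $(E_8,3)$, $(F_4,2)$ and $(G_2,3)$. For $(G_2,2)$ we have $D=2.87\ldots$ and $1-2\operatorname{Re}s=2$. So $\beta\ne0$.

Part (2) follows, since $\sigma$ and $H$ each separate the remaining channels. For (3), note that $\sigma_1\sigma_2$ permutes cyclically the lines of $I,H,H\sigma$, and also those of $1,\sigma,\U$. These six elements are dependent. Choose a relation which is an eigenvector of $\sigma_1\sigma_2$. As $1,\sigma,\U$ are independent, it involves $I$.
\end{proof}

On a block with $a\ne c$, part (1) and \eqref{JM} give
\begin{equation}\label{cross}
\beta\Big(1-\frac{\theta_b\theta_d}{\theta_a\theta_c}\Big)p_d\sigma p_b=p_d(I-H-\alpha)p_b.
\end{equation}

\subsection{Triangles and tetrahedra}

Choose the trivalent vertex so that $I$ is the composite of two copies of it. The wheel with three spokes gives a trilinear form $t(a,b,c)$ on $M_{ab}\ot M_{bc}\ot M_{ca}$. For three distinct pairwise neighbouring labels it is non-zero in $\D$, by Lemma \ref{nonzero}. We use the following quantities.
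\begin{itemize}
\item For $b\sim a$, the vector $h_{ab}\in M_{aa}$ is $t(a,a,b)$ with $M_{ab}\ot M_{ba}$ contracted. We put $\Gamma_a(b,c)=(h_{ab},h_{ac})$. In $\D$ this matrix is real and positive semidefinite, by unitarity.
\item The operator $A_{ab}$ on $M_{aa}$ is obtained by inserting $h_{ab}$ into $t(a,a,a)$.
\item The number $\Theta(a,b,c)$ is the contraction of $t(a,b,c)$ with $t(c,b,a)$.
\item The number $\Delta(a,b,c,d)$ is the contraction of the four forms on the oriented boundary of a tetrahedron.
\end{itemize}
In the last two, labels may be repeated. For distinct $a,b,c$ we have
\[
\Theta(a,a,b)\doteq\Gamma_a(b,b),\qquad\Delta(a,a,b,c)\doteq\Gamma_a(b,c)\Theta(a,b,c).
\]

Let $a\sim c$. The indices of $B(a,c)$ are among $a$, $c$ and their common neighbours. On this block $I=tt^*$ has rank one, $t^*t=1$, and $t$ is an eigenvector of $\End(V\ot V)$. Put $t_b=p_bt$ and $t_b^*=t^*p_b$. Drawing the wheels gives
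\begin{equation}\label{ent}
t_b^*t_b\doteq\Theta(a,b,c),\qquad t_b^*Ht_d\doteq\Delta(a,b,c,d).
\end{equation}
For a common neighbour $b$ we also get
\begin{equation}\label{ent0}
t_a\doteq h_{ac},\quad p_aHt_b\doteq\Theta(a,b,c)h_{ab},\quad p_aHp_a\doteq A_{ac},\quad p_aHp_c\doteq h_{ac}\ot h_{ca}.
\end{equation}
The same holds with $a$ and $c$ exchanged, and for the transposed entries. So if $B(a,c)$ is matched, then all $\Theta$ and $\Delta$ containing $a$ and $c$ agree. So do $\Gamma_c(b,d)$ and $(h_{cb},A_{ca}h_{cd})$, whenever each of $b,d$ is $a$ or a common neighbour.

Next let $a\neq f$ be arbitrary, and let $b,b',c$ be distinct, pairwise neighbouring, common neighbours of $a$ and $f$. In $B(a,f)$ we have
\begin{equation}\label{bip}
\begin{aligned}
\tr(p_bHp_cH)&\doteq\Theta(a,b,c)\,\Theta(f,b,c),\\
\Theta(b,b',c)\tr(p_bHp_{b'}Hp_cH)&\doteq\Delta(a,b,b',c)\,\Delta(f,c,b',b),
\end{aligned}
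\end{equation}
with compatible orientations. The first identity does not need $b'$. Also $\tr(p_bH)\doteq\Gamma_b(a,f)$.

\begin{lemma}\label{far}
Let $f\ne a$ and $f\not\sim a$. Suppose that $\Theta(a,g,g')$ agrees for all common neighbours $g'$ of $a$ and $g$, either for all indices $g$ of $B(a,f)$ or for two neighbouring ones. Then $B(a,f)$ is matched.
\end{lemma}

\begin{proof}
The block is a line, or Lemmas \ref{rigid} and \ref{nonzero} apply to it. Its indices differ by roots, except for antipodal ones in an orthoplex block of $E_8$. So we need only treat such a pair $b,\bar b$ with equal twists. As before, it suffices to show that $y_by_{\bar b}$ agrees. By rotation and Lemma \ref{rigid}(2), this is a known non-zero multiple of $y'_ay'_f$, where the prime refers to $B(b,\bar b)$. If $\theta_a\ne\theta_f$, we are done.

Otherwise consider the orthoplex with eight axes centred at $\frac12(a+f)$. Up to a common factor, the twists on its axes are $q^{\pm2x_j}$. If three axes had $q^{2x_j}=\pm1$ and both ends in the alcove, two neighbouring labels would have the same twist, contrary to \eqref{gap}. There is an index $g$ on a third axis for which the hypothesis holds: fold a point on such an axis, or take one of the two given indices. Its twist is not repeated in $B(b,\bar b)$, so $y'_g$ agrees. By \eqref{bip} and Lemma \ref{rigid}(2), the product $\Theta(a,g,b)\Theta(a,g,\bar b)$ is a known non-zero multiple of $y'_ay'_g$. Hence $y'_a$ agrees, and so does $y'_f$.
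\end{proof}

\subsection{The induction}

Call a label $a$ \emph{settled} if there is an isometry between the two versions of $M_{aa}$ which preserves $t(a,a,a)$ and all $h_{ab}$. Call it \emph{complete} if, in addition, $B(a,f)$ is matched for all $f\ne a$. The block $B(f,a)$ is dual to $B(a,f)$, so it is then matched too. The label $0$ is complete.

\begin{lemma}\label{settled}
If all labels $e$ with $|e|^2\le|c|^2-2n(c)+2$ are complete, then $c$ is settled.
\end{lemma}

\begin{proof}
By Lemma \ref{cyc}, the $h_{ce}$ for these $e\sim c$ span $M_{cc}$ in $\D$. For every $f\sim c$ the number $\Gamma_c(e,f)$ agrees. It is computed in $B(e,f)$, or in $B(e,c)$ if $f=e$. So there is an isometry preserving all $h_{cf}$, and it remains to show that each $A_{ce}$ agrees.

Let $N\subset M_{cc}$ be spanned by $h_{ce}$ and by the $h_{cf}$ with $f\sim e$. It is non-degenerate, since $\Gamma_c$ is semidefinite, and the compression of $A_{ce}$ to $N$ agrees. View $y\in N^\perp$ as a vector of $B(e,c)$. By \eqref{ent0}, $Iy=0$ and $Hy=A_{ce}y$ lies in the summand $M_{cc}$. For a common neighbour $f$, equation \eqref{cross} gives $p_f\sigma y=0$. So $p_fH^2y=0$ by Lemma \ref{box}(2). Also $t^*Hy=0$. These equations say that $Hy\in N^\perp$.

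Thus $N^\perp$ is stable under $\End(V\ot V)$, and by \eqref{JM} we have $\sigma^2=\theta_e/\theta_c$ on it. It therefore lies in a single channel, determined by the twists. So $A_{ce}$ acts on $N^\perp$ by the same scalar in both categories. The dual argument shows that $A_{ce}$ preserves $N$.
\end{proof}

\begin{proposition}\label{edge}
Let $a\sim c$ and $|a|<|c|$. Suppose that all labels of norm less than $|a|$ are complete, and that $B(a,b)$ is matched for all $b\sim a$ with $|b|<|c|$. Then $B(a,c)$ is matched.
\end{proposition}

\begin{proof}
We may assume $a\ne0$. By Lemma \ref{settled}, $a$ is settled. If $c$ is a low index, then $c$ is settled too, by the same lemma, unless $(a,c)=(\vartheta,\omega_1)$. For $F_4$ this is no exception, since then $M_{cc}=0$.

For $E_8$ the exceptional block is a sum of three lines, with indices $\vartheta,\omega_1,\omega_7$ of distinct twists. We apply Lemma \ref{rigid} with $\Pi=I$, $\lambda_1=q^{-12}$ and $\lambda_2=-1$. Lemmas \ref{nonzero} and \ref{cyc} give $y_{\omega_7},y_{\omega_1}\ne0$. Suppose $y_\vartheta=0$ in $\D$. The coefficients in Lemma \ref{rigid}(2) for that index are $1-q^{\pm12}\ne0$, so its line is an eigenline of $\sigma$ for $\lambda_1$ or $\lambda_2$. By \eqref{JM} the square of this eigenvalue is $q^{36}$, which is false for $\ell\ge33$. So the block is matched. From now on $c$ is settled whenever it is low.

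\smallskip
\noindent\emph{Step 1: the numbers $\Theta(a,c,d)$ agree for all common neighbours $d$, with one case postponed.}
If $|d|<|c|$, use $B(a,d)$. If there is a common neighbour $e$ with $|e|<|a|$, apply \eqref{bip} in $B(e,d)$.

Suppose there is no such $e$. A lattice point neighbouring $a$ and $c$ has the form $f=c+\gamma$, and $|f|^2=|c|^2+2\langle a,\gamma\rangle$. If $\langle a,\gamma\rangle\ge2$, then folding $a-\gamma$ would give such an $e$. Hence $|f|^2\le|c|^2+2$ for all these $f$.

We claim that at most one label $d$ attains this bound. Suppose $d\neq d'$ both do. They are not neighbours. If $|d-d'|^2=6$, then $d+d'=a+c$, which contradicts their norms. If $|d-d'|^2=4$, there are lattice points $f,f'$ neighbouring $a,c,d,d'$, with $f+f'=d+d'$ and $|f-f'|^2=4$. They lie on a further axis of the orthoplex containing these four points. Then $|f|^2+|f'|^2=2|d|^2$, so $|f|=|d|$. This makes $d$, $f$ and $d'$ conjugate under $W$, which is absurd.

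Put $y_f=t_f^*t_f$. Then $\sum y_f=1$, and all $y_f$ agree except perhaps $y_c$ and $y_d$. If $c$ is settled, we are done. If there is a low common neighbour $b$, we apply Lemma \ref{box}(3) to
\[
t_b^*ITt=y_b\sum_f\theta_fy_f.
\]
By \eqref{JM}, $\sigma Tt$ is a known multiple of $T^{-1}t$. So the left side is a known combination of $y_b$ and of the two numbers $t_b^*HT^{\pm1}t$. These are sums of the $\Delta(a,b,c,f)$ with known coefficients, and they agree because $B(a,b)$ is matched. Thus $\sum\theta_fy_f$ agrees. As $\theta_c\ne\theta_d$, so does $y_d$.

In the remaining case the indices are among $a,c,d$, and only $a$ is low. We treat it at the end.

\smallskip
\noindent\emph{Step 2: $\Gamma_c(b,b')$ agrees for low common neighbours with $b=b'$ or $b\sim b'$.}
We first check that the traces in \eqref{bip} agree for every label $f\ne a$ to which they apply. If $f\not\sim a$, use Lemma \ref{far} with the indices $b$ and $c$. If $f\sim a$, then \eqref{ent} expresses them through numbers $\Theta$ and $\Delta$ which contain $a$ and one of $b,b'$, and through $\Theta(a,c,f)$. These all agree. Hence $\Theta(f,b,c)$ and $\Delta(f,c,b',b)$ agree whenever their labels are distinct. For $f=a$ this follows from $B(a,b)$.

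Now expand $t^*t=1$ in $B(b,c)$. The only other terms are $\Gamma_b(c,c)$, which agrees because $B(a,b)$ is matched, and $\Gamma_c(b,b)$. So the latter agrees. If $b\sim b'$, expand $t_{b'}^*Ht$ in $B(b,c)$, which is a known multiple of $\Theta(b,b',c)$. The terms with repeated labels are multiples of $\Gamma_b(b',c)$, $\Gamma_{b'}(b,c)$ and $\Gamma_c(b,b')$. The first two agree because $B(a,b)$ and $B(a,b')$ are matched. So the third agrees.

\smallskip
\noindent\emph{Step 3: the low rows and columns.}
Identify the two versions of each summand of $B(a,c)$ other than a non-low $c$, and of its dual. For a common neighbour $b$ we use $t_b$ and $t_b^*$. For $a$ and a low $c$ we use the isometries. Let $b$ be low, and let $d$ be low or a common neighbour. We claim that the entries of every $x\in\End(V\ot V)$ between $b$ and $d$ agree.

For $I$ and $H$ this follows from \eqref{ent}, \eqref{ent0} and Step 1. By Lemma \ref{box}(2), it is enough to treat one of $\sigma$ and $H^2$. Equation \eqref{cross} treats $\sigma$ unless $\theta_b\theta_d=\theta_a\theta_c$, so assume this equality. Then $b$ and $d$ are equal or neighbours, since otherwise the right side of \eqref{cross} is a non-zero entry of $I$ in $\D$. By \eqref{gap}, either $\{b,d\}=\{a,c\}$ or both are common neighbours.

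If both are low, we use $p_dH^2p_b=\sum_fp_dHp_fHp_b$. Each term agrees by the case of $H$, except for a non-low $f=c$. That term agrees by Step 2.

If $d$ is not low, then $|b|<|a|$. For otherwise $|a|<|b|<|c|<|d|$, and \eqref{gap} gives
\[
0<\big(C(d)-C(a)\big)-\big(C(c)-C(b)\big)<2\ell.
\]
So $B(b,d)$ is matched. By rotation, the quotient of our entries of $\sigma$ and $H$ is a quotient of entries of $\sigma^{-1}$ and $I$ in that block. Hence it agrees.

\smallskip
\noindent\emph{Step 4: conclusion.}
Let $L^*$ be the span of the low covectors. By Lemma \ref{two} and unitarity, $L$ and $L^*$ generate the block and its dual under $\End(V\ot V)$ in $\D$. By Step 3, the pairings between the vectors $xL$ and the covectors $L^*x'$ agree. They have full rank, so these vectors also span in $\C$, with the same linear relations. We obtain an isomorphism of blocks which commutes with $\End(V\ot V)$ and is the identity on $L$ and $L^*$. By Step 3 it preserves $t_d$ and $t_d^*$ for every common neighbour $d$. So it commutes with all $p_b$ for $b\ne c$, and therefore with $p_c$.

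In the postponed case $L=M_{aa}$. The entries on $L$ agree by \eqref{ent0} and \eqref{cross}, so the isomorphism exists as before. By \eqref{JM} it commutes with $T$ on $L+\sigma^{\pm1}L$, which is the whole block. The twists of $a,c,d$ are distinct, so it commutes with their projections.
\end{proof}

\subsection{The isomorphism}

We show by induction on $|a|$ that every label is complete. Lemma \ref{settled} shows that $a$ is settled. Proposition \ref{edge}, applied to the larger neighbours $c$ in order of their norm, shows that all $B(a,c)$ with $c\sim a$ are matched. Lemma \ref{far} gives the other blocks.

Choose a gauge which is given by our isometries on the spaces $M_{aa}$. It preserves all $t(a,a,a)$ and $t(a,a,b)$. On triangles with distinct vertices, consider the ratio $r$ of the two versions of $t$. It is an alternating $2$-cochain because the numbers $\Theta$ agree, and a cocycle because the numbers $\Delta$ agree. By Lemma \ref{acyc} we can make it trivial by changing the gauge on the lines $M_{ab}$ with $a\ne b$. The gauge then intertwines $\U$, $I$ and $H$ on every block. By Lemma \ref{box}(2) it intertwines $\sigma$. Lemma \ref{crit} now completes the proof of Theorem \ref{Cat}.

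\section{The $S$-matrices and the isomorphism in all genera}\label{Higher}

It remains to remove the hypothesis on the $S$-matrix. Let $S$ now be the unitary $S$-matrix of $\D$, and let $\boldsymbol\theta$ be the diagonal matrix of twists.

\begin{lemma}\label{sign}
Let $\C$ be a modular category with the fusion rules and twists of $\D$. Then its dimensions are $\varepsilon(a)d_a$ for a sign character $\varepsilon$.
\end{lemma}

\begin{proof}
The dimensions form a character of the fusion ring, so they equal $S_{ax}/S_{0x}$ for some label $x$. By the balancing equation and Verlinde's formula, the unnormalized $S$-matrix of $\C$ is
\[
\boldsymbol\theta^{-1}\,\overline S\operatorname{diag}(\delta_y)\,S\,\boldsymbol\theta^{-1},\qquad
\delta_y=\frac{(\overline S\boldsymbol\theta S)_{yx}}{S_{0y}S_{0x}}.
\]
The modular relations give $|(\overline S\boldsymbol\theta S)_{yx}|=|S_{yx}|$. The $S$-matrix of any modular category is a multiple of a unitary matrix \cite[Proposition 2.12]{ENO}. Hence $|S_{xy}|/S_{0y}$ is independent of $y$, and so equals $d_x$. Summing the squares gives $d_x=1$. Thus $x$ is invertible, and $\varepsilon(a)=S_{ax}/S_{a0}$ is multiplicative under fusion. Its values are $\pm1$, because dimensions are real.
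\end{proof}

Let $\V$ be as in Theorem \ref{Main}, and let $\C$ be its modular category. With $\varepsilon$ as in Lemma \ref{sign}, the category $\C^\varepsilon$ has the fusion rules, twists and dimensions of $\D$. By the balancing equation it has the same modular data. Theorem \ref{Cat} gives $\C\simeq\D^\varepsilon$, with all labels fixed, and Theorem \ref{BKEP} gives the isomorphism of modular functors. The character $\varepsilon$ is unique, because it is the sign of the dimensions $S_{0\lambda}/S_{00}$ of $\C$. This proves Theorem \ref{Main}.

\end{document}
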